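\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\Pi}{\varPi}

\begin{document}

\title[Restriction estimates for dispersing billiards]
{On eigenfunction restriction estimates and $L^p$-bounds for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the complement of finitely many strictly convex obstacles in a closed surface of nonpositive curvature, for instance a Sinai billiard table. We show that the $L^2$-norm of a Dirichlet eigenfunction over a geodesic segment is smaller than the universal bound $O(\la^{1/4})$ by a power of $\log\la$. The estimate is uniform over all segments, including those on periodic orbits that graze the boundary, and it yields a logarithmic improvement of the $L^p$-bounds for $2<p<6$. This answers, for concave boundaries, a question of Sogge and Zelditch. The proof uses the fact that a grazed obstacle acts on a Gaussian beam like a knife edge. The part of the beam that hits it is spread too widely to concentrate again. The part that gets past obeys a one-dimensional Schr\"odinger equation with absorption, for which the convexity of Jacobi fields gives decay.
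\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g)$ be a smooth compact surface without boundary whose curvature $K$ is nonpositive. Remove from it finitely many open discs with disjoint closures, each bounded by a smooth curve of positive geodesic curvature, and call the remaining surface $M$. Then $\partial M$ is strictly concave, and the billiard flow on $M$ is of the dispersing type introduced by Sinai \cite{Sinai}. The basic example is a flat torus with a round hole. We ask how much the Dirichlet eigenfunctions
$$-\Delta_g e_\la=\la^2e_\la \ \text{ in } M,\qquad e_\la|_{\partial M}=0,$$
can concentrate along billiard trajectories. Let $\Pi$ be the set of geodesic segments in $M$ of length at most one. They are allowed to touch the boundary.

\begin{theorem}\label{thm}
There is an absolute constant $c>0$ such that, for every $M$ as above,
\begin{equation}\label{1.1}
\sup_{\gamma\in\Pi}\Bigl(\int_\gamma|e_\la|^2\,ds\Bigr)^{1/2}\le C_M\,\la^{\frac14}(\log\la)^{-c}\,\|e_\la\|_{L^2(M)},\qquad \la\ge2.
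\end{equation}
\end{theorem}

Nothing is assumed about the horizon or about the periodic orbits. By odd reflection the theorem also applies to a square with a round hole.

On any closed surface one has
\begin{equation}\label{1.2}
\sup_{\gamma\in\Pi}\|e_\la\|_{L^p(\gamma)}\le C\la^{\frac14}\|e_\la\|_{L^2(M)},\qquad 2\le p\le4,
\end{equation}
by Burq, G\'erard and Tzvetkov \cite{BGT}, and
\begin{equation}\label{1.3}
\|e_\la\|_{L^p(M)}\le C\la^{\frac12(\frac12-\frac1p)}\|e_\la\|_{L^2(M)},\qquad 2\le p\le6,
\end{equation}
by Sogge \cite{S88}. Both bounds are attained on the sphere. Bourgain \cite{Bo} and Sogge \cite{S11} showed that improving \eqref{1.2} for $p=2$ is equivalent to improving \eqref{1.3} for $2<p<6$. Sogge and Zelditch \cite{SZ} then obtained a gain of $o(1)$ in both when $K\le0$, and Blair and Sogge \cite{BS18} made the gain logarithmic. For later developments, including the exponent $p=6$, see \cite{BS19}, \cite{HS}, \cite{Bl} and \cite{Zh}. All of these works concern manifolds without boundary.

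Sogge and Zelditch asked for analogues of their results in the presence of a boundary, and expected this to be hard. Some condition on the boundary is needed, since the whispering gallery modes of the disc attain the general bounds of Smith and Sogge \cite{SS07}, which are larger than \eqref{1.3}. For Dirichlet eigenfunctions on a surface with strictly concave boundary, \eqref{1.3} was proved by Grieser \cite{Gr} (see also \cite{SS94}), and \eqref{1.2} by Ariturk \cite{Ar}. We shall use both facts. The class of surfaces considered here is the one in which Jung and Zelditch \cite{JZ} studied nodal domains. We know of no earlier improvement of \eqref{1.2} or \eqref{1.3}, even by a factor $o(1)$, that holds for all dispersing billiards.

Interpolating \eqref{1.1} with \eqref{1.2} gives a logarithmic gain in \eqref{1.2} for $2\le p<4$. We also obtain the corresponding result for \eqref{1.3}.

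\begin{corr}\label{cor}
If $M$ is as above and $2<p<6$, there is a $c(p,M)>0$ such that
$$\|e_\la\|_{L^p(M)}\le C\la^{\frac12(\frac12-\frac1p)}(\log\la)^{-c(p,M)}\|e_\la\|_{L^2(M)},\qquad\la\ge2.$$
\end{corr}

The difficulty comes from orbits that graze the boundary. The proofs in \cite{SZ} and \cite{BS18} use the Hadamard parametrix on the universal cover. Here the supremum in \eqref{1.1} may include a periodic orbit with a tangency in every period, so the same plan would require composing about $\log\la$ diffractive parametrices. Nor can such orbits be discarded as a set of measure zero, as they are in the proof of quantum ergodicity for billiards \cite{ZZ}.

We use instead that a Gaussian beam, of width $\la^{-1/2}$, is much wider than the diffractive layer, of width $\la^{-2/3}$. We can therefore cut out a thin sliver around each tangent ray at a small cost in $L^2$, and the obstacle then acts like a knife edge. The part of the beam that hits it is reflected into a fan which is wider by a power of $\la$, and which never focuses because $K\le0$. The transverse profile of the other part solves a Schr\"odinger equation on the line, except that from time to time it is multiplied by a cutoff to a half-line. Since the total mass absorbed is at most one, most time intervals see almost no absorption, and on these there is a dispersive estimate.

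Several ingredients are borrowed. The knife-edge picture is classical in the theory of open resonators \cite{W}. Our estimates for rays are crude forms of the distortion and complexity bounds for dispersing billiards \cite{CM}. The use of a Sobolev norm of order less than $\frac12$ to tolerate repeated cutting comes from the study of piecewise hyperbolic maps \cite{BG}. The reduction to beams follows \cite{Bo}.

\section{Proof of geodesic restriction bounds}

We may assume that $e=e_\la$ is real with norm one, and that $\la$ is large. Rays will be followed in the universal cover of $X$, where the discs lift to compact strictly convex sets, which we call obstacles. After scaling the metric, we may assume that the injectivity radius of $X$ and the distance between any two obstacles exceed $100$. We may also assume that the signed distance $d_O$ to an obstacle $O$, negative inside, is smooth and has level curves of positive curvature where $|d_O|\le1$. Along a unit speed geodesic in this region,
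\begin{equation}\label{2.1}
d_O''\approx1-(d_O')^2.
\end{equation}
In particular, a geodesic entering $O$ at a small angle $\vt$ stays inside for a time $\approx\vt$ and reaches a depth $\approx\vt^2$.

Put
$$h=\la^{-1/2},\qquad\e=\la^{-\eta},\qquad Y=\e^{-2},\qquad T=c_0\log\la.$$
Constants $C$ depend only on $M$, and $N$ denotes an absolute constant. We write $U\lessapprox V$ if $U\le\e^{-N}V$. We take $\eta>0$ to be a small absolute constant, so that each bound $U\lessapprox\la^{-1/200}$ below implies $U\le\e$. We then take $c_0>0$ so small that each factor $C^T$ below is at most $\e^{-1/100}$.

Given a unit speed geodesic $\gamma_0$, let $\theta\mapsto\gamma_\theta(0)$ be the unit speed geodesic through $\gamma_0(0)$ perpendicular to it. Let $r\mapsto\gamma_\theta(r)$ be the geodesics leaving this curve at right angles. In the coordinates $(r,\theta)$ the metric is $dr^2+A(r,\theta)^2d\theta^2$. Writing $A'=\partial_rA$, we have $A=1$ and $A'=0$ at $r=0$. Set
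$$y=\theta/h,\qquad\tau_0(r)=\int_0^rA(r',0)^{-2}\,dr',\qquad S(\tau)=e^{i\tau\partial_y^2/2}.$$
Fix $\zeta\in C_0^\infty((-3,3))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-2,2]$. Finally, let
$$H=-\frac1{2\la}(\Delta_g+\la^2)$$
with Dirichlet conditions, so that $He=0$. The theorem will follow from a decay estimate for beams.

\begin{proposition}\label{prop}
Let $\ell\le1$, and suppose that $\gamma_0([0,\ell])\subset M$ has distance at least $1/\log\la$ from $\partial M$. Let $\Omega$ be the $Rh$-neighborhood of this segment, where $1\le R\le\log\la$. Let
\begin{equation}\label{2.2}
f=(hA)^{-1/2}e^{i\la r}\beta(r)\,\zeta(y/Y)\,\bigl(S(\tau_0(r))w_0\bigr)(y),
\end{equation}
where $\beta\in C_0^\infty((0,\ell))$ and $w_0\in\mathcal S(\R)$ satisfy $\|\beta\|_{C^2}\le1$ and $\sum_{k+l\le6}\|y^k\partial_y^lw_0\|_2\le1$. Then
\begin{equation}\label{2.3}
\frac1T\int_0^T\|e^{-itH}f\|_{L^2(\Omega)}^2\,dt\le CRT^{-1/5}.
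\end{equation}
\end{proposition}

Let us first see why this implies \eqref{1.1}. Let $\sigma^{-1}$ and $R$ be small powers of $T$, to be chosen, and let $\gamma\in\Pi$. By \eqref{2.1}, the part of $\gamma$ within $10\sigma$ of $\partial M$ has length $O(\sigma^{1/2})$. By H\"older's inequality and \eqref{1.2} with $p=3$, the $L^2$-norm of $e$ over this part is $O(\sigma^{1/12}\la^{1/4})$.

At the remaining points $q=\gamma(s)$ we have the usual reproducing formula
\begin{equation}\label{2.4}
e(q)=\la^{1/2}\int e^{i\la d(q,z)}\alpha(q,z)e(z)\,dV(z)+O(\la^{-10}).
\end{equation}
Here $\alpha$ is supported where $\sigma\le d(q,z)\le2\sigma$, and each of its derivatives is bounded by a power of $1/\sigma$. This is \cite[Lemma 5.1.3]{Sbook} for the metric $\sigma^{-2}g$. The boundary plays no role because of finite propagation speed.

Let $(r,x)$ be Fermi coordinates about $\gamma$, with $x$ the signed distance to the extended geodesic. We split the integral in \eqref{2.4} by means of $\zeta(x/Rh)$, and decompose the outer part dyadically in $|x|$. The piece with $|x|\approx\mu$ defines an operator from $L^2(M)$ to $L^2(\gamma)$ of norm $O(\sigma^{-N}\mu^{-1/2})$. Indeed, suppose that $\mu/\sigma$ is small. Then
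$$d(q,z)=|r-s|+x^2\Phi(s,r,x),\qquad|\partial_s\Phi|\approx\sigma^{-2}.$$
For fixed $r$, after the substitution $x=\mu x'$, H\"ormander's theorem on nondegenerate oscillatory integrals \cite[Theorem 2.1.1]{Sbook} applies at frequency $\la\mu^2$. It gives the norm $\la^{1/2}\mu^{1/2}(\la\mu^2)^{-1/2}$, up to a power of $\sigma$. If $\mu\approx\sigma$, the same theorem applies directly, since $\nabla_z\partial_sd\ne0$ off the geodesic. Summing over $\mu\gtrsim Rh$, we find that the outer part contributes $O(\sigma^{-N}\la^{1/4}R^{-1/2})$.

The inner part consists of two terms, one on each side of $q$. For either of them, let $\gamma_0$ start at $q$ and run along the geodesic toward that side. In the associated coordinates $(r,\theta)$, the function $d(q,z)-r$ is $\theta^2$ times a smooth function. So the term equals $\la^{1/4}\langle F,e\rangle$, where
$$F=(hA)^{-1/2}e^{i\la r}b(r,y).$$
Here $b$ is supported where $\sigma/2\le r\le5\sigma/2$ and $|y|\le CR$, and each of its derivatives is bounded by a power of $R/\sigma$. The support of $F$ lies in the $3Rh$-neighborhood $\Omega$ of $\gamma_0([0,3\sigma])$. Since $He=0$,
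$$|\langle F,e\rangle|^2\le\Bigl\|\frac1T\int_0^Te^{-itH}F\,dt\Bigr\|_2^2\le\frac2T\,\|F\|_2\int_0^T\|e^{-itH}F\|_{L^2(\Omega)}\,dt.$$
Expand $S(-\tau_0(r))b(r,\cdot)$ in a Fourier series in $r\in[0,1]$, and multiply by a cutoff in $C_0^\infty((0,3\sigma))$ which equals one on its support. This writes $F$ as a linear combination of functions of the form \eqref{2.2}, with coefficients whose absolute values sum to $O((R/\sigma)^N)$. Hence \eqref{2.3} gives $|\langle F,e\rangle|\le C(R/\sigma)^NT^{-1/20}$. Altogether,
$$\|e\|_{L^2(\gamma)}\le C\la^{1/4}\bigl(\sigma^{1/12}+\sigma^{-N}R^{-1/2}+(R/\sigma)^NT^{-1/20}\bigr).$$
Taking $R=T^{1/(80N)}$ and $\sigma=R^{-1/(4N)}$ yields \eqref{1.1}.

\medskip

To prove the proposition we need some facts about rays. Continue the rays $\gamma_\theta$, $|\theta|\le\la^{-9/20}$, by the law of reflection. We shall have to let them go through certain obstacles. We therefore allow the obstacles to be switched off during some time intervals, each of which contains a whole passage of all the rays by one obstacle. We call the resulting family a \emph{fan}.

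Away from tangencies, the pullback of the metric under $(r,\theta)\mapsto\gamma_\theta(r)$ is still $dr^2+A^2d\theta^2$. Consider a reflection at time $r_c$, at the boundary point with arclength parameter $s$ and curvature $\kappa>0$. Let $\vt\in(0,\pi)$ be the angle between the ray and the boundary. Then $A$ is continuous, and
\begin{equation}\label{2.5}
A''=-KA\ \text{ between reflections},\qquad A'_+=A'_-+\frac{2\kappa A}{\sin\vt}\ \text{ at }r=r_c.
\end{equation}
Moreover,
\begin{equation}\label{2.6}
\partial_\theta s=\pm\frac A{\sin\vt},\qquad\partial_\theta r_c=\pm A\cot\vt,\qquad\partial_\theta\vt=\pm\Bigl(\frac{\kappa A}{\sin\vt}+A'_-\Bigr).
\end{equation}
These are the usual formulas for a reflected wave front \cite[Chapter 3]{CM}; the computation is the same on any surface. By \eqref{2.5}, $A$ is convex and nondecreasing in $r$, so $A\ge1$. The curvature $B=A'/A$ of the fronts satisfies $B'=-K-B^2$. Hence $0\le B\le C+1/(r-r_c)$, where $r_c$ is the time of the last reflection, and $B\le C$ if there has been none. For a bounded time after a reflection,
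\begin{equation}\label{2.7}
A=A_-J_1+\Bigl(A'_-+\frac{2\kappa A_-}{\sin\vt}\Bigr)J_2\approx A_-\Bigl(1+\frac{r-r_c}{\sin\vt}\Bigr).
\end{equation}
Here $A_-$ and $A_-'$ are the incoming values at $r_c$, and $J_1\approx1$ and $J_2\approx r-r_c$ are the fundamental solutions of Jacobi's equation along the outgoing ray.

\begin{lemma}\label{rays}
Fix a fan and a time $T'\le2T$. Call $\theta$ singular if, at some time $r\le T'+5$, the ray $\gamma_\theta$ is tangent to an obstacle that is switched on.

\textup{(a)} There are at most $C^T$ singular values.

\textup{(b)} Suppose that $[\theta_0-D,\theta_0+D]$ consists of nonsingular values, and put $D'=C^{-T}D$. Then for $|\theta-\theta_0|\le D'$ and $r\le T'$, away from the reflections,
$$|\partial_\theta\log A|\le1/D',\qquad|\partial_\theta^2\log A|\le1/D'^2,\qquad B^2\le1/D'.$$
For these $\theta$, and $r$ in any subinterval of $[0,T']$ of length one, the projection of $\gamma_\theta(r)$ to $X$ has bounded multiplicity.
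\end{lemma}

\begin{proof}
Consider the curve $\theta\mapsto\gamma_\theta(r)$ over an interval in which the rays have had the same reflections, none of them in the last half unit of time. Its curvature is bounded. We call it a \emph{short front} if its length $L=\int A\,d\theta$ is less than a suitable small constant. During the next five units of time its rays can meet only one obstacle $O$, and until they do, they stay $O(L)$-close in position and direction.

At most one of them is tangent to $O$, because the least value of $d_O$ along the unreflected ray has $\theta$-derivative $\pm A$. On the rays that hit $O$, \eqref{2.6} gives $|\partial_\theta\cos\vt|\approx A$. Therefore $\vt$, $s$ and $r_c$ vary by $O(L^{1/2})$. By \eqref{2.7}, these rays form a little later a front of length $O(\int A_-/\sin\vt\,d\theta)=O(L^{1/2})$. Thus a short front produces at most one singular value and, between one and five units of time later, a bounded number of short fronts. This proves (a).

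For (b), choose times $0=\varrho_0<\varrho_1<\cdots$ with $1\le\varrho_{i+1}-\varrho_i\le3$, so that $\gamma_{\theta_0}$ has no reflection within one unit of $\varrho_i$ when $i\ge1$. We claim that there are numbers $D_i\ge C^{-i-1}D$ such that, at time $\varrho_i$, the rays with $|\theta-\theta_0|\le D_i$ form a short front on which
$$|\partial_\theta^k\log A|+|\partial_\theta^kB|\le D_i^{-k},\qquad k=1,2.$$
This is clear for $i=0$. Assume it for some $i$, and write
$$\theta=\theta_0+D_i\xi,\qquad A_*=A(\varrho_i,\theta_0),\qquad a=A_*D_i.$$
We shall show for $|\xi|\le\frac12$ that $AD_i$ and the first two $\xi$-derivatives of $\log A$ are bounded throughout the step, and that those of $B$ are bounded at its end. We can then take $D_{i+1}=D_i/C$.

The first two $\xi$-derivatives of the position and direction at time $\varrho_i$ are $O(a)$. So along the unreflected rays $A\approx A_*$, and $A/A_*$ and $A'/A_*$ have bounded derivatives in $(r,\xi)$ up to order two. This settles a step without reflections.

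If one ray is reflected during the step then all are, since there are no tangencies and $r_c$ varies by $O(a^{1/2})$. Now $\cos\vt$ stays in $(-1,1)$ for $|\xi|\le1$, while $|\partial_\xi\cos\vt|\approx a$. Hence, for $|\xi|\le\frac12$, $\sin\vt$ is comparable to a constant $\vt_*$ satisfying
$$a\le C\vt_*^2.$$
By \eqref{2.6} and its derivative, the first two $\xi$-derivatives of $s$, $\vt$ and $r_c$ are $O(a/\vt_*)=O(\vt_*)$. The functions $J_1,J_2$ depend smoothly on $(r-r_c,s,\vt)$, and $J_2$ vanishes when $r=r_c$. Thus \eqref{2.7} gives, for $k\le2$,
$$|\partial_\xi^kA|\le CA_*\bigl(1+(r-r_c)/\vt_*\bigr)\le CA,\qquad|\partial_\xi^kA'|\le CA_*/\vt_*.$$
At the end of the step $A\approx A_*/\vt_*$, so $AD_i\le C\vt_*$, and the claim follows. We have also shown that $B^2\le C\vt_*^{-2}\le C/D_i$.

Finally, shrink the interval once more by a constant factor. In each step the incoming rays are then graphs over the ray $\gamma_{\theta_0}$, and they are strictly ordered in $\theta$ because $A>0$. The same holds for the outgoing rays, since the expression for $A$ in \eqref{2.7} stays positive for $r\ge r_c-\vt_*/C$, and $r_c$ varies by much less than $\vt_*/C$. This gives the bounded multiplicity.
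\end{proof}

We now choose the fans that will carry the beam. Put
$$\delta=\la^{-2/5},\qquad\omega=\la^{-1/10}.$$
Follow $\gamma_0$. Whenever it comes within $\delta$ of a new obstacle $O$, consider the least value of $d_O$ on its continuation as a geodesic. If this is less than $-\delta$, let the ray reflect; then $\sin^2\vt\ge\delta/C$ by \eqref{2.1}. Otherwise, call the time $r$ at which the minimum is attained a \emph{grazing time}, and switch the obstacles off during $[r-1,r+1]$. This rule defines the \emph{main fan}, and from now on $\tau_0$ refers to its central ray. The reflection and grazing times of this ray are at least $90$ apart.

Let $r_*\le\infty$ be the first time at which $A(r,0)\ge\la^{1/100}$ and which is at least $10$ away from all reflection and grazing times. Put $T'=\min(r_*,T+2)$. For $r\le T'+5$ we have $A(r,0)\le C\la^{1/100}$, except possibly just after a last reflection. In that case $A(r,0)\le C\la^{1/100}\delta^{-1/2}$, and no other obstacle is within reach.

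We claim that the main fan has no singular values for this $T'$, and that near each grazing time its rays are within $\delta$ of $\gamma_0$. Indeed, a step of free flight multiplies $A$ by a factor comparable to one, and by \eqref{2.7} a step with a reflection multiplies it by a factor comparable to $1/\sin\vt$. So as long as the rays have had the same reflections as $\gamma_0$, with comparable values of $\sin\vt$, we have $A(r,\theta)\le C^TA(r,0)$ between steps. As they approach the next obstacle, they therefore differ from $\gamma_0$ in position and direction by at most
$$C^T\la^{1/100-9/20}=o(\delta).$$
They miss the obstacle if $\gamma_0$ misses it by more than $\delta$, and if $\gamma_0$ is reflected then so are they, with comparable values of $\sin\vt$. The claim follows by induction.

Thus Lemma~\ref{rays}(b) applies to the main fan with $\theta_0=0$ and $D'=C^{-T}\la^{-9/20}$. This covers the range $|y|\le3Y$, where it gives
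\begin{equation}\label{2.8}
h/D'\lessapprox\la^{-1/20},\qquad|A(r,\theta)/A(r,0)-1|\lessapprox\la^{-1/20}.
\end{equation}

Let $r_1<r_2<\cdots$ be the grazing times up to $T'$, together with $r_*$ if $r_*\le T+2$. We call these the \emph{events}. Note that $r_1>\ell+2\omega$. Let $\mathcal F_j$ be the fan in which the obstacles are switched off only around the grazing times before $r_j$. Its singular values are defined as in Lemma~\ref{rays}, up to time $T+7$.

Suppose that $r_j$ is a grazing time. By the claim and \eqref{2.1}, a ray of the main fan can be inside the grazed obstacle only when $|r-r_j|\le C\delta^{1/2}=o(\omega)$, and it enters at an angle $O(\delta^{1/2})$. So $\mathcal F_j$ agrees with the main fan for $r\le r_j-\omega$. On the rays of $\mathcal F_j$ that hit this obstacle, \eqref{2.7} gives $A\ge\omega\delta^{-1/2}/C$ for $r\ge r_j+\omega$. If $r_j=r_*$, we agree to count all rays as hitting, and use \eqref{2.8} instead. In both cases,
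\begin{equation}\label{2.9}
A\ge\tfrac12\la^{1/100}\quad\text{on the hitting rays of }\mathcal F_j\text{ with }|y|\le3Y,\ r\ge r_j+\omega.
\end{equation}

At each event we introduce two smooth cutoffs $\chi_j(y)$ and $\psi_j(y)$, with values in $[0,1]$ and $k$-th derivatives $O_k(\e^{-k})$. All distances here are measured in $y$. At a grazing time at most one ray is tangent to the obstacle, and it separates the rays that hit from those that miss. We take $\chi_j$ to be monotone, to vanish on the hitting rays and within $\e$ of the tangent ray, and to equal one on the missing rays at distance at least $3\e$ from it. It is constant if no ray is tangent, and $\chi_j=0$ if $r_j=r_*$.

We take $\psi_j$ to be supported on the hitting rays with $|y|\le2Y$ that have distance at least $\e$ from the singular values of $\mathcal F_j$. It is to equal one on the hitting rays with $|y|\le Y$ for which this distance is at least $3\e$. By Lemma~\ref{rays}(a), $1-\chi_j-\psi_j$ vanishes on $[-Y,Y]$ outside a set of measure $C^T\e$.

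With $r_0=0$ and $\chi_0=1$, define
\begin{equation}\label{2.10}
W(r)=S(\tau_0(r)-\tau_0(r_j))\,\chi_jw_j\quad(r_j\le r<r_{j+1}),\qquad w_{j+1}=W(r_{j+1}-0),
\end{equation}
the last interval ending at $T'$. This will be the profile of the transmitted beam.

The norm $\sum_{k+l\le6}\|(\e y)^k(\e\partial_y)^lw\|_2$ increases by at most a constant factor under $S(\tau)$, $|\tau|\le1$, and under multiplication by $\chi_j$ or $\psi_j$. Since $\tau_0(r)\le r$, this norm is at most $C^T$ for all the profiles $w$ that occur below. In particular,
\begin{equation}\label{2.11}
\sum_{l\le4}\|\partial_y^lw\|_\infty\lessapprox1,\qquad\|w\|_{L^2(|y|\ge Y)}+\|\partial_yw\|_{L^2(|y|\ge Y)}\le C^T\e^4.
\end{equation}

These bounds do not prevent $w_j$ from concentrating in the slivers that we cut out. For this we recall that multiplication by the indicator function of a half-line is bounded on $H^{1/4}(\R)$ \cite{St}. By averaging, so is multiplication by any monotone function with values in $[0,1]$, with a uniform bound. As $S(\tau)$ is unitary on this space, we get $\|w_j\|_4\le C\|w_j\|_{H^{1/4}}\le C^T$. H\"older's inequality and \eqref{2.11} now give
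\begin{equation}\label{2.12}
\|(1-\chi_j-\psi_j)w_j\|_2\le C^T\e^{1/4}.
\end{equation}

We can now construct an approximation to $e^{-itH}f$. Given a fan and a profile $w(r,y)$, put $\tilde w=\zeta(y/Y)w$ and form the \emph{beam}
$$u(t,z)=\sum\pm(hA)^{-1/2}e^{i\la r}\beta(r-t)\,\tilde w(r,y).$$
The sum is over the $(r,\theta)$ for which $\gamma_\theta(r)$ projects to $z$, and the sign starts as $+$ and changes at each reflection. At a point of reflection the incoming and outgoing terms have the same $r$, $\theta$ and $A$, so they cancel exactly. Since $dV=hA\,dr\,dy$, the $L^2(M)$-norm of such a sum is at most the square root of the multiplicity times the $L^2(dr\,dy)$-norm of $\beta\tilde w$.

We stop the transverse evolution briefly at each event, so that the supports of the profiles do not move while they pass the obstacle. Let $\tau(r)$ be a $C^{1,1}$ function which equals $\tau_0(r_j)$ for $|r-r_j|\le\omega$, and equals $\tau_0(r)$ at distance at least $2\omega$ from the events. Since $B\le C\delta^{-1/2}$ on the central ray, we can arrange that $|\tau'|\le C$ and $|\tau''|\le C\la^{1/5}$. Let $t_j=\max(r_j-2,0)$, and put $t_{j+1}=T$ if $j$ is the last index. We use the following beams.
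\begin{itemize}
\item For $j\ge0$ and $t_j\le t\le t_{j+1}$, $u_j$ is the beam on the main fan with profile $S(\tau(r)-\tau_0(r_j))\chi_jw_j$.
\item For $j\ge1$ and $t_j\le t\le T$, $v_j$ is the beam on $\mathcal F_j$ with profile $S(\tau(r)-\tau_0(r_j))\psi_jw_j$ for $r\le r_j$, and $\psi_jw_j$ for $r\ge r_j$.
\end{itemize}
By the choice of the cutoffs, the rays on which these beams are supported meet the obstacles only in transversal reflections. Hence the beams belong to $H^2(M)\cap H_0^1(M)$. Also $u_0(0)=f$.

We claim that each of these beams satisfies
\begin{equation}\label{2.13}
\|(i\partial_t-H)u\|_2\le C\e.
\end{equation}
In the coordinates $(r,\theta)$ we have
$$A^{1/2}\Delta_gA^{-1/2}=\partial_r^2+\tfrac12K+\tfrac14B^2+A^{-1/2}\partial_\theta A^{-1}\partial_\theta A^{-1/2}.$$
So, by Lemma~\ref{rays}(b), $(i\partial_t-H)u$ is obtained from $u$ by replacing $\beta\tilde w$ with
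\begin{multline}\label{2.14}
\beta\bigl(i\tilde w_r+\tfrac12A^{-2}\tilde w_{yy}\bigr)+\frac1{2\la}\Bigl((\beta\tilde w)_{rr}+\bigl(\tfrac12K+\tfrac14B^2\bigr)\beta\tilde w\Bigr)\\
+\beta A^{-2}\,O\Bigl(\frac h{D'}|\tilde w_y|+\frac{h^2}{D'^2}|\tilde w|\Bigr).
\end{multline}
On the support of $\psi_j$ in $\mathcal F_j$ we apply the lemma with $D=h\e/2$. There $h/D'\lessapprox1$, and the multiplicity is $\lessapprox1$. Thus in all cases $B^2\lessapprox\la^{1/2}$, and by \eqref{2.11} the second term in \eqref{2.14} is $\lessapprox\la^{-1/2}$.

Consider first $u_j$, and the part of $v_j$ with $r\le r_j-\omega$. These lie on the main fan, so the multiplicity is bounded, and the last term in \eqref{2.14} is $\lessapprox\la^{-1/20}$ by \eqref{2.8}. The first term equals
$$\tfrac12\beta\Bigl((A^{-2}-\tau')\,\zeta(y/Y)\,w_{yy}+A^{-2}\,[\partial_y^2,\zeta(y/Y)]w\Bigr).$$
By \eqref{2.8}, $|A^{-2}-\tau'|\lessapprox\la^{-1/20}$, except for $r$ within $2\omega$ of an event, where it is bounded. So the first summand has norm $\lessapprox\la^{-1/20}$. The commutator has norm at most $C^T\e^4$, by \eqref{2.11}.

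On the rest of $v_j$ the profile does not depend on $r$, and the first and last terms in \eqref{2.14} are $\lessapprox A^{-2}$. The range $|r-r_j|\le\omega$ contributes $\lessapprox\omega^{1/2}$ to the norm. By \eqref{2.9}, the range $r\ge r_j+\omega$ contributes $\lessapprox\la^{-1/50}$. This proves \eqref{2.13}.

At time $t_j$ the beams $u_{j-1}$, $u_j$ and $v_j$ all lie on the main fan, in the range $r<r_j-2\omega$. The profile of $u_{j-1}-u_j-v_j$ there is
$$S(\tau_0(r)-\tau_0(r_j))(1-\chi_j-\psi_j)w_j.$$
There are at most $T$ events. Duhamel's formula, \eqref{2.12} and \eqref{2.13} therefore give
\begin{equation}\label{2.15}
\Bigl\|e^{-itH}f-u_j(t)-\sum_{1\le i\le j}v_i(t)\Bigr\|_2\le\e^{1/5},\qquad t_j\le t\le t_{j+1}.
\end{equation}

It remains to estimate this approximation on $\Omega$. The parts of the beams with $r$ within $2\omega$ of an event have norm $\lessapprox\omega^{1/2}$. By \eqref{2.9}, the part of $v_i$ with $r\ge r_i+2\omega$ is pointwise $\lessapprox(h\la^{1/100})^{-1/2}$. As $\Omega$ has area $O(Rh)$, its norm in $L^2(\Omega)$ is $\lessapprox\la^{-1/200}$. Up to an error controlled by \eqref{2.12}, what is left is the beam on the main fan with profile $W(r)$, restricted to the $r$ at distance more than $2\omega$ from the events.

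For fixed $r\le T'$, the front $\{\gamma_{hy}(r):|y|\le3Y\}$ of the main fan is parametrized with speed $\approx hA(r,0)$, and its length is at most $\la^{-1/4}$. If it meets $\Omega$, it has distance at least $1/(2\log\la)$ from $\partial M$. Its curvature is then $O(\log\la)$, so it is an almost straight segment perpendicular to the central ray.

Suppose that this ray makes an angle of at most $\pi/4$ with the axis of $\Omega$, in either direction. Then the front meets $\Omega$ in an arc of length $O(Rh)$, which corresponds to an interval $I(r)$ of values of $y$ with
$$|I(r)|\le CR/A(r,0).$$
The values of $r$ in a unit interval for which the front meets $\Omega$, and the angle exceeds $\pi/4$, have measure $O(\la^{-1/4})$. We put $I(r)=\emptyset$ for these $r$ and when the front misses $\Omega$. Integrating in $t$, we conclude that \eqref{2.3} will follow if we show that
\begin{equation}\label{2.16}
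\int_0^{T'}\|W(r)\|_{L^2(I(r))}^2\,dr\le CRT^{4/5}.
\end{equation}

The function $A(r)=A(r,0)$ is convex, so it lies below its chords. Integrating the inverse square of a chord gives
$$|\tau_0(r)-\tau_0(r')|\ge\frac{|r-r'|}{A(r)A(r')}.$$
The kernel of $S(\tau)$ has modulus $(2\pi|\tau|)^{-1/2}$. The factors of $A$ therefore cancel, and
$$\bigl\|\mathbf 1_{I(r)}\,S(\tau_0(r)-\tau_0(r'))\,\mathbf 1_{I(r')}\bigr\|_{L^2\to L^2}\le CR\,|r-r'|^{-1/2}.$$
By duality and Schur's test, for any interval $J\subset[0,T']$ of length at most $L$,
\begin{equation}\label{2.17}
\int_J\|S(\tau_0(r))w\|_{L^2(I(r))}^2\,dr\le CRL^{1/2}\|w\|_2^2.
\end{equation}

Take $L=T^{2/5}$, and divide $[0,T']$ into $O(T/L)$ intervals $J$ of length at most $L$. Let
$$m_J=\sum_{r_j\in J}\bigl(\|w_j\|_2^2-\|\chi_jw_j\|_2^2\bigr)$$
be the mass absorbed during $J$. These differences telescope, so $\sum_Jm_J\le1$. On $J$, the profile $W(r)$ differs in $L^2$ from a free solution $S(\tau_0(r))w$ with $\|w\|_2\le1$ by at most
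$$\sum_{r_j\in J}\|(1-\chi_j)w_j\|_2\le(Lm_J)^{1/2}.$$
Here we used that $(1-\chi_j)^2\le1-\chi_j^2$, and that $J$ contains at most $L$ events. By \eqref{2.17}, the left side of \eqref{2.16} is thus at most
$$C\sum_J\bigl(RL^{1/2}+L^2m_J\bigr)\le C\bigl(RTL^{-1/2}+L^2\bigr)\le CRT^{4/5}.$$
This proves Proposition~\ref{prop}, and with it Theorem~\ref{thm}. \qed

\section{Proof of $L^p$-bounds}

Away from the boundary, Corollary~\ref{cor} will follow from Theorem~\ref{thm} and a Kakeya--Nikodym inequality. Near the boundary we use the fact that a thin collar carries little mass. We keep the normalizations of the last section.

\begin{lemma}\label{collar}
Let $M_\rho$ be the set of points within $\rho$ of $\partial M$. There is a $c_1>0$, depending on $M$, such that $\|e\|_{L^2(M_\rho)}^2\le C\rho^{c_1}$ for $1/\log\la\le\rho\le1$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. Near $\partial M$ the metric is $dx^2+G(s,x)^2ds^2$, $0\le x\le1$, where $G(s,0)=1$ and $\partial_xG>0$. In this proof primes denote $x$-derivatives, and norms and inner products are those of $L^2(\partial M,ds)$. Let
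$$Q(x)=\la^2+\partial_sG^{-2}\partial_s,\qquad\text{so that}\qquad\langle Q'z,z\rangle\approx\|\partial_sz\|^2.$$
For a real function $z$ with $z(0)=0$, put $F_z=z''+Qz$ and $E_z=\|z'\|^2+\langle Qz,z\rangle$. If $\chi(x)$ is smooth and vanishes near $x=1$, then
\begin{gather}
E_z'=\langle Q'z,z\rangle+2\langle F_z,z'\rangle,\label{3.1}\\
\int\chi\,\bigl(\|z'\|^2-\langle Qz,z\rangle\bigr)\,dx=-\int\bigl(\chi'\langle z',z\rangle+\chi\langle F_z,z\rangle\bigr)\,dx.\label{3.2}
\end{gather}

The function $v=G^{1/2}e$ satisfies $\|F_v\|\le C\|v\|$. Since $\|\nabla e\|_{L^2(M)}=\la$, \eqref{3.1} shows that $|E_v|\le C\la^2$ on $[0,1]$. Then \eqref{3.2} gives
\begin{equation}\label{3.3}
\int_0^\xi\|v'\|^2\,dx\le C\xi\la^2,\qquad\la^{-1/2}\le\xi\le\tfrac12.
\end{equation}

Let $\nu=\rho^{1/2}$, and let $b=\zeta(Q(0)/\nu\la^2)$, which is a Fourier multiplier in $s$. The multiplier $m=\la^2(1-b)^2Q(0)^{-1}$ has norm $O(1/\nu)$. Pair the equation
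$$Q(0)v=F_v-v''-(Q(x)-Q(0))v$$
with $\zeta(x/\rho)mv$ and integrate by parts. Using \eqref{3.3}, we obtain
\begin{equation}\label{3.4}
\int_0^\rho\|(1-b)v\|^2\,dx\le C\rho/\nu=C\rho^{1/2}.
\end{equation}

For $z=bv$ we have $\|\partial_sz\|\approx\la\|z\|$ and $|\langle Qz,z\rangle|\le C(\nu+x)\la^2\|z\|^2$. The symbol of $b$ is supported at frequencies $\approx\la$, and its derivative is $O(1/\nu\la)$. Schur's test for the Fourier coefficients therefore shows that $[Q(x),b]=[Q(x)-Q(0),b]$ has norm $O(\la x/\nu)$. Hence $\|F_z\|\le C(1+\la x/\nu)\|v\|$.

Put $\mu(\xi)=\int_0^\xi\|z\|^2\,dx$, and let $\nu\le\xi\le\nu^{3/4}$. By \eqref{3.3},
$$\int_0^{4\xi}\|F_z\|\,\|z'\|\,dx\le C\la^2\xi^{3/2}/\nu\le C\la^2\nu^{1/8}.$$
Since $E_z(0)\ge0$, \eqref{3.1} gives $\la^2\mu(\xi)\le CE_z(x)+C\la^2\nu^{1/8}$ for $\xi\le x\le4\xi$. Average this in $x$ against a bump function on $(\xi,4\xi)$, and use \eqref{3.2} to replace $E_z$ by $2\langle Qz,z\rangle$, at a cost of $O(\la\nu^{-2})$. The result is
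$$\mu(\xi)\le C_1\bigl(\mu(4\xi)-\mu(\xi)\bigr)+C\nu^{1/8},$$
so that $\mu(\xi)\le\frac{C_1}{C_1+1}\mu(4\xi)+C\nu^{1/8}$. Iterating from $\xi=\nu$ to $\xi\approx\nu^{3/4}$, we find that $\mu(\nu)$ is bounded by $C$ times a positive power of $\nu$. Together with \eqref{3.4}, this proves the lemma.
\end{proof}

To prove Corollary~\ref{cor} it suffices to treat $p=5$, since we can then interpolate with \eqref{1.3} for $p=2$ and $p=6$. Blair and Sogge \cite{BS17} proved that on a closed surface $X$, if
$$\|\phi\|_{L^2(X)}+\la^{-1}\|(\Delta_g+\la^2)\phi\|_{L^2(X)}\le1,$$
then
\begin{equation}\label{3.5}
\|\phi\|_{L^5(X)}\le C\la^{3/20}\sup_\gamma\|\phi\|_{L^2(\mathcal T_h(\gamma))}^{1/5}.
\end{equation}
Here $\mathcal T_h(\gamma)$ is the $h$-neighborhood of a unit geodesic segment $\gamma$ in $X$. Such a tube is swept out by a family of geodesics $\gamma_\theta$ with $|\theta|\le Ch$. So \eqref{1.1} gives $\|e\|_{L^2(\mathcal T_h(\gamma)\cap M)}\le C(\log\la)^{-c}$.

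Multiply $e$ by a cutoff which equals one outside $M_\rho$, vanishes on $M_{\rho/2}$, and has $k$-th derivatives $O(\rho^{-k})$. After division by $C/\rho$, the product satisfies the hypothesis of \eqref{3.5}. Consequently
$$\|e\|_{L^5(M\setminus M_\rho)}\le C\rho^{-1}\la^{3/20}(\log\la)^{-c/5}.$$
On the other hand, H\"older's inequality, Lemma~\ref{collar} and \eqref{1.3} give
$$\|e\|_{L^5(M_\rho)}\le\|e\|_{L^2(M_\rho)}^{1/10}\|e\|_{L^6(M)}^{9/10}\le C\rho^{c_1/20}\la^{3/20}.$$
We finish the proof by taking $\rho=(\log\la)^{-c/10}$. \qed

\section{Concluding remarks}

We have not tried to optimize the exponent $c$, and the value that the proof gives is very small. For closed surfaces of negative curvature the gain in \eqref{1.1} is $(\log\la)^{-1/2}$ \cite{BS18}, and we expect the same for billiards with finite horizon. A first step would be to replace \eqref{2.16} by exponential decay when $A(r,0)$ grows exponentially. A gain of a power of $\la$ would need a different idea. Our argument uses the evolution only up to time $c_0\log\la$, and on this time scale there are quasimodes that concentrate on a hyperbolic closed geodesic \cite{EN}.

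The endpoints $p=4$ in \eqref{1.2} and $p=6$ in \eqref{1.3} are not covered. There one must also rule out focusing at points, including points in the diffractive layer, and Lemma~\ref{collar} does not help with this. We have also used the Dirichlet condition in the exact cancellation of the incoming and outgoing beams. For the Neumann condition the reflected amplitude would have to be corrected.

Finally, the restriction to surfaces enters through \eqref{2.9}. In higher dimensions a grazing reflection spreads the beam strongly in only one transverse direction, so the reflected profile could not be frozen as it was here.

\begin{thebibliography}{99}
\bibitem{Ar} S. Ariturk, \emph{Concentration of eigenfunctions near a concave boundary}, Comm. Partial Differential Equations \textbf{36} (2011).
\bibitem{BG} V. Baladi and S. Gou\"ezel, \emph{Good Banach spaces for piecewise hyperbolic maps via interpolation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009).
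\bibitem{Bl} M. D. Blair, \emph{Nonconcentration of eigenfunctions in microlocal Kakeya--Nikodym norms: a phase space approach}, arXiv:2607.28882.
\bibitem{BS17} M. D. Blair and C. D. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds of eigenfunctions in higher dimensions}, Comm. Math. Phys. \textbf{356} (2017).
\bibitem{BS18} M. D. Blair and C. D. Sogge, \emph{Concerning Toponogov's theorem and logarithmic improvement of estimates of eigenfunctions}, J. Differential Geom. \textbf{109} (2018).
\bibitem{BS19} M. D. Blair and C. D. Sogge, \emph{Logarithmic improvements in $L^p$ bounds for eigenfunctions at the critical exponent in the presence of nonpositive curvature}, Invent. Math. \textbf{217} (2019).
\bibitem{Bo} J. Bourgain, \emph{Geodesic restrictions and $L^p$-estimates for eigenfunctions of Riemannian surfaces}, in Linear and Complex Analysis, Amer. Math. Soc., 2009.
\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007).
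\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.
\bibitem{EN} S. Eswarathasan and S. Nonnenmacher, \emph{Strong scarring of logarithmic quasimodes}, Ann. Inst. Fourier \textbf{67} (2017).
\bibitem{Gr} D. Grieser, \emph{$L^p$ bounds for eigenfunctions and spectral projections of the Laplacian near concave boundaries}, Ph.D. thesis, UCLA, 1992.
\bibitem{HS} X. Huang and C. D. Sogge, \emph{Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. \textbf{239} (2025).
\bibitem{JZ} J. Jung and S. Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. \textbf{364} (2016).
\bibitem{Sinai} Ya. G. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys \textbf{25} (1970).
\bibitem{SS94} H. F. Smith and C. D. Sogge, \emph{$L^p$ regularity for the wave equation with strictly convex obstacles}, Duke Math. J. \textbf{73} (1994).
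\bibitem{SS07} H. F. Smith and C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. \textbf{198} (2007).
\bibitem{S88} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988).
\bibitem{Sbook} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, 2nd ed., Cambridge Univ. Press, 2017.
\bibitem{S11} C. D. Sogge, \emph{Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions}, Tohoku Math. J. \textbf{63} (2011).
\bibitem{SZ} C. D. Sogge and S. Zelditch, \emph{On eigenfunction restriction estimates and $L^4$-bounds for compact surfaces with nonpositive curvature}, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014.
\bibitem{St} R. S. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. \textbf{16} (1967).
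\bibitem{W} L. A. Weinstein, \emph{Open Resonators and Open Waveguides}, Golem Press, 1969.
\bibitem{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. \textbf{175} (1996).
\bibitem{Zh} C. Zhang, \emph{Sharp logarithmic improvements for spectral projections}, arXiv:2612.01971.
\end{thebibliography}

\end{document}
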